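\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}

\newcommand{\rt}{\sqrt{n\log n}}

\title{The Exact Complexity of Optimal Triangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 2012, Fekete proved that it is NP-hard to find a MaxMin Length triangulation of $n$ points in the plane. For this problem, as for minimum-weight triangulation, the fastest known exact algorithms take time $n^{O(\sqrt n)}$. We give an algorithm that finds an optimal triangulation in time $2^{O(\rt)}$ and polynomial space, for any sum or bottleneck objective on edges or triangles. We then prove that this exponent is the right one. Unless the Exponential Time Hypothesis fails, a MaxMin Length triangulation cannot be found in time $2^{o(\rt)}$, or even approximated within a polynomial factor in that time.
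\end{abstract}

\section{Introduction}

A triangulation $\Delta$ of a set $P$ of $n$ points in the plane divides the convex hull of $P$ into triangles that meet face to face and have vertex set $P$. A point set usually has exponentially many triangulations, and applications ask for one that is best with respect to lengths, angles or areas. A few such criteria can be optimized in polynomial time. Others are NP-hard, among them minimizing the total edge length~\cite{MR} and maximizing the length of the shortest edge~\cite{F}. The latter is the {\em MaxMin Length triangulation} problem.

NP-hardness does not tell us how much time an optimal triangulation costs. The standard exact approach guesses a separator of $O(\sqrt n)$ points in the unknown optimum. Naming a point takes $\log n$ bits, so the running time is $2^{O(\sqrt n\log n)}$. Hardness proofs, on the other hand, usually start from {\sc Planar 3SAT}, which can be solved in time $2^{O(\sqrt n)}$. One might expect one of these two bounds to be the truth.

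We show that neither is. Every sum or bottleneck criterion on edges or triangles can be optimized in time $2^{O(\rt)}$ (Theorem~\ref{th:alg}). To our knowledge, this is the first improvement in the order of the exponent, even for minimum-weight triangulation. Under the Exponential Time Hypothesis (ETH), MaxMin Length triangulation has no algorithm with running time $2^{o(\rt)}$ (Theorem~\ref{th:lower}). The algorithm uses separators that are larger than necessary by a factor of $\sqrt{\log n}$, but whose points can be named in batches of about $\log n$. The lower bound uses stacks of parallel edges whose common slope carries $\Omega(\log n)$ bits across a wire, at a cost of $O(1)$ points per wire.

\paragraph{Related Work.}
The book by De Loera, Rambau, and Santos~\cite{DRS} gives general background. Edelsbrunner and Tan~\cite{ET} minimized the longest edge in quadratic time, and Bern et al.~\cite{BEEMT} solved several other bottleneck problems by edge insertion. Lloyd~\cite{Ll} proved that it is NP-complete to decide whether a given set of segments contains a triangulation. Mulzer and Rote~\cite{MR} proved that minimum-weight triangulation is NP-hard. Fekete~\cite{F} did the same for MaxMin Length, ruled out polynomial approximation factors, and asked for exact methods. Integer programming was later used to solve instances in practice~\cite{FHHST}.

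Separator-based exact algorithms for minimum-weight triangulation were given by Lingas~\cite{Li} and by Knauer and Spillner~\cite{KS}. Marx and Miltzow~\cite{MM} gave an $n^{O(\sqrt n)}$ framework that can also count triangulations; see Rote~\cite{R} for the current state of exact and approximate counting. For the Euclidean TSP in the plane, de Berg et al.~\cite{BBKK} improved $n^{O(\sqrt n)}$ to $2^{O(\sqrt n)}$. Our lower bound excludes such an improvement for triangulations.

We borrow several ideas. Lemma~\ref{le:part} is in the spirit of Matou\v{s}ek's simplicial partitions~\cite{Ma}, and the way it thins out vertical walls resembles Chazelle's hive graph~\cite{C}. Packing several variables into one choice from a large domain is common in lower bounds under ETH; see, e.g.,~\cite{LMS}. The device of forcing an edge through a point by a close pair is due to Fekete~\cite{F}.

\section{A Faster Algorithm}

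A {\em plane graph} on $P$ has straight edges whose relative interiors are pairwise disjoint and contain no point of $P$. In this section, $P$ may contain collinear points.

\subsection{An Auxiliary Partition}

We first divide the vertices of a plane graph into small convex groups, so that each edge meets only a constant number of them. Enclose $P$ in the interior of an axis-parallel box. A {\em trapezoid} is an open convex region bounded by two vertical lines, a top line and a bottom line. Each of the last two passes through two points of $P$ or contains a horizontal side of the box. A vertical side may have length zero.

\begin{lemma}
\label{le:part}
Let $G$ be a plane graph on a set $P$ of $n$ points with distinct $x$-coordinates, and let $1\le B\le n$ be an integer. Then $P$ can be covered by $O(n/B)$ pairwise disjoint cells, each a trapezoid or a single point of $P$, such that every cell contains fewer than $4B$ points and every edge meets at most six of the trapezoids.
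\end{lemma}

\begin{proof}
Say that an edge $e$ is {\em below} an edge $f$ if some vertical line meets the relative interiors of both, and meets $e$ lower. For disjoint convex sets in the plane this relation is acyclic~\cite{GY}. Fix a linear order that extends it. We pass through the edges twice.

\medskip
{\em First pass, from bottom to top.}
Every point of $P$ emits an upward ray, initially of mass $1$. When we reach an edge $e$, consider the rays that meet its relative interior and have not been stopped. If their total mass is at least $4B$, we {\em select} $e$ and stop these rays at $e$. We then call both endpoints of $e$ {\em special} and set the mass of their rays to $B$.

If the ray from an endpoint of $e$ meets the relative interior of an edge $f$, then $e$ is below $f$. Hence the mass of a ray is final before it is first counted. If $k$ edges are selected, the stopped mass is at least $4Bk$ and the total mass is at most $n+2Bk$. So $k\le n/(2B)$, and there are at most $n/B$ special points. Moreover,
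\begin{equation}
\label{eq:load}
\text{the rays that cross an unselected edge have total mass less than $4B$.}
\end{equation}

Draw the box and the selected edges. From each special point, draw a {\em standing wall} upward and a {\em hanging wall} downward, until they hit a selected edge or the box. This divides the box into trapezoids. Split every trapezoid that has more than $B$ points into parts with at most $B$ points, by vertical segments that avoid $P$. At most $n/B$ segments are needed, and we count them as hanging walls too. Call the resulting faces the {\em initial trapezoids}. There are at most $2n/B$ hanging walls. The standing walls are rays of mass $B$, so by~(\ref{eq:load}) every edge crosses at most three of them.

\medskip
{\em Second pass, from top to bottom.}
Suppose we reach an unselected edge $f$ that crosses at least three hanging walls, in their current state. We draw the part of $f$ between the leftmost and the rightmost of these crossings, and call it a {\em shelf}. The two outer walls are left unchanged. From each of the other hanging walls crossed by $f$, we erase the part below $f$.

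No later edge crosses what remains of a shortened wall, because such an edge would be above $f$. So each wall is shortened at most once, and there are at most $2n/B$ shelves. For the same reason, later erasures on an outer wall take place strictly below the shelf. Thus the ends of a shelf remain in the interior of walls.

\medskip
{\em The cells.}
The cells are the special points and the open faces of the final drawing inside the box. They are disjoint and cover $P$. The vertices of the drawing are the corners of the box, the ends of walls and shelves, and at most three crossings with standing walls per shelf. Hence there are $O(n/B)$ cells.

Walls leave every special point both upward and downward. Every other end of a wall or shelf lies in the interior of a drawn segment. So no face has an angle larger than $\pi$, and all faces are convex. Drawn parts of two different edges of $G$ can meet only in a special point, and such a point is leftmost or rightmost in every incident face. Hence each face has a single top side and a single bottom side, so it is a trapezoid.

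A selected edge meets no face. The relative interior of an unselected edge meets the drawing in at most three points of standing walls, together with either one shelf or at most two points of hanging walls. So it meets at most six faces.

It remains to count the points in a face $C$. If the top of $C$ lies on a shelf, then the rays of all points in $C$ cross the edge of that shelf. By~(\ref{eq:load}), there are fewer than $4B$ of them. Otherwise $C$ contains no erased point of a wall, because going up from such a point we meet a shelf before we meet a selected edge or the box. Then $C$ lies in an initial trapezoid and has at most $B$ points.
\end{proof}

\subsection{Separators with Short Descriptions}

We use the theorem of Lipton and Tarjan~\cite{LT}: from a planar graph with $r$ nodes and nonnegative node weights, one can delete $O(\sqrt r)$ nodes so that each remaining component has at most two thirds of the total weight. The point of the next lemma is that the family $\mathcal X$ does not depend on the graph.

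\begin{lemma}
\label{le:sep}
Given a set $P$ of $n\ge2$ points, one can list, in time $2^{O(\rt)}$ and polynomial space, a family $\mathcal X$ of subsets of $P$, each of size $O(\rt)$, with the following property. For every plane graph $G$ on $P$, there is an $X\in\mathcal X$ such that every component of $G-X$ has at most $2n/3$ vertices.
\end{lemma}

\begin{proof}
After a shear, the points have distinct $x$-coordinates. Let $B=\lceil\log_2 n\rceil$. Call a subset of $P$ a {\em batch} if it has fewer than $4B$ points and is a single point or the intersection of $P$ with a trapezoid. There are $O(n^6)$ batches. Let $\mathcal X$ consist of all unions of at most $c\sqrt{n/B}$ batches, for a sufficiently large constant $c$. These sets have size $O(\sqrt{nB})=O(\rt)$, and their number is $n^{O(\sqrt{n/B})}=2^{O(\rt)}$.

Given $G$, take the $r=O(n/B)$ cells of Lemma~\ref{le:part}. Shrink each trapezoid slightly to a closed convex polygon that has the same points of $P$ in its interior and no corner on an edge. The cells are now disjoint compact convex sets. An edge {\em traverses} a cell if it meets the cell but has no endpoint in it. Each edge traverses at most six cells. For every two cells that are joined by an edge of $G$, choose one such edge, and let $F$ be the set of chosen edges.

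We claim that $|F|=O(r)$, by the sampling argument of Clarkson and Shor~\cite{CS}. Keep each cell independently with probability $1/2$. Keep an edge of $F$ if both of its end cells are kept and none of the cells it traverses is kept. This happens with probability at least $2^{-8}$. Contracting the kept cells turns the kept edges into a simple planar graph. Taking expectations gives $2^{-8}|F|\le 3r/2$.

Next we build a planar graph $H$. The edges of $F$ that traverse a cell form disjoint chords, which cut the cell into convex {\em pieces}. A cell without chords is a single piece. Place a node in each piece and a node on each chord, and join each chord node to the nodes of its two adjacent pieces. This connects the nodes of each cell by a tree. For each $f\in F$, add a path that starts at the node of the piece containing one endpoint of $f$, visits the chord nodes of $f$ in order, and ends at the node of the piece containing the other endpoint.

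To draw $H$, follow the edges of $F$ outside their end cells, and use straight segments from the node of each piece to the required points on its boundary. This drawing has no crossings. The graph $H$ has at most $r+12|F|=O(r)$ nodes. In each cell, give one node a weight equal to the number of points in the cell, and give the other nodes weight zero. Let $Y$ be a Lipton--Tarjan separator of $H$.

Mark every cell that contains a node of $Y$. For every chord node in $Y$, also mark the two end cells of its edge. Let $X$ be the set of points in marked cells. At most $3|Y|=O(\sqrt{n/B})$ cells are marked, so $X\in\mathcal X$. If an edge of $G$ joins two unmarked cells, then their trees avoid $Y$, and so does the path of the edge of $F$ between them. Hence all cells that contain vertices of one component of $G-X$ have their nodes in one component of $H-Y$. They therefore contain at most $2n/3$ points.
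\end{proof}

\subsection{Computing Optimal Triangulations}

A triangle with corners in $P$ is {\em empty} if it contains no other point of $P$, even on its boundary. A {\em packing} is a set of empty triangles with disjoint interiors. The sides of these triangles form a plane graph, so every packing extends to a triangulation. All triangulations of $P$ have the same number of triangles, so they are exactly the packings of maximum cardinality.

We assume that sums of weights can be compared in polynomial time. For sums of Euclidean lengths, this means working in the usual real RAM model.

\begin{theorem}
\label{th:alg}
Given $n$ points in the plane and arbitrary weights on their empty triangles, a triangulation of maximum total weight can be computed in time $2^{O(\rt)}$ and polynomial space.
\end{theorem}

\begin{proof}
We solve a more general problem. An instance $(P,\mathcal A)$ consists of $n$ points and a set $\mathcal A$ of weighted empty triangles. We want a packing within $\mathcal A$ of maximum cardinality and, subject to this, of maximum weight. If $n$ is below a suitable constant, we use brute force.

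Otherwise, let $P^+$ consist of $P$ and the corners of a large triangle around it. A {\em guess} consists of
\begin{itemize}
\item a set $X$, obtained by adding the three corners to a member of the family of Lemma~\ref{le:sep} for $P^+$, and
\item a plane graph $G$ on $X$ whose edges avoid $P\setminus X$, and each of whose open faces contains at most $2(n+3)/3$ points of $P$.
\end{itemize}
Ajtai et al.~\cite{ACNS} proved that any $k$ points carry only $2^{O(k)}$ plane graphs. (Collinear points do not matter, since a small perturbation preserves all plane graphs.) These graphs are closed under deleting edges, so backtracking lists them with polynomial delay. Hence all guesses can be listed in time $2^{O(\rt)}$ and polynomial space.

For each guess and each open face $\varphi$ of $G$, we recursively solve the instance with point set $P\cap(\varphi\cup X)$ and with those triangles of $\mathcal A$ whose interior lies in $\varphi$. The union of the answers over all faces is a packing. We return the best packing found.

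For correctness, take an optimal packing and extend it to a triangulation $\Delta$ of $P^+$. Let $X$ consist of the three corners and the set that Lemma~\ref{le:sep} provides for $\Delta$. Let $G$ be the subgraph of $\Delta$ induced by $X$. Two points of $P$ in the same face of $G$ can be joined within that face by a curve that avoids all other vertices. Each edge of $\Delta$ crossed by the curve has an endpoint outside $X$, and any two vertices of a triangle are adjacent. So the two points lie in the same component of $\Delta-X$. It follows that $(X,G)$ is a guess. Every triangle of the optimal packing has its interior in one face of $G$, so by induction this guess produces an optimal answer.

Each recursive instance has at most $2(n+3)/3+O(\rt)\le 3n/4$ points, and a guess has at most $2n$ faces. The running time therefore satisfies
\begin{equation}
\label{eq:rec}
t(n)\le 2^{O(\rt)}\,t(3n/4).
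\end{equation}
The exponents decrease geometrically, so $t(n)=2^{O(\rt)}$. The recursion has depth $O(\log n)$ and uses polynomial space on each level.
\end{proof}

The theorem covers the usual criteria.

\begin{corollary}
\label{co:criteria}
For arbitrary weights on edges or on triangles, the sum, the minimum, the maximum, and the sorted vector of the weights (in lexicographic order) can each be minimized or maximized over all triangulations in time $2^{O(\rt)}$. This includes minimum-weight, maximum-weight, and MaxMin Length triangulation.
\end{corollary}

\begin{proof}
For sums, give the weight of a hull edge to each empty triangle that has it as a side, and give half the weight for any other edge. Negate the weights to minimize. For sorted vectors, rank the distinct weights in increasing or decreasing order, as required, and replace a weight of rank $i$ by $\pm(3n)^i$. A triangulation has fewer than $3n$ edges and fewer than $3n$ triangles, so the sum of the new weights orders triangulations lexicographically. The minimum and the maximum are first entries of sorted vectors.
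\end{proof}

A triangulation may arise from many guesses, so the recursion does not count exactly. It does allow approximate counting.

\begin{corollary}
\label{co:count}
For $0<\gamma<1$, the number of triangulations of $n$ points can be estimated within a factor of $e^{\pm\gamma}$, with probability at least $3/4$, in time $\gamma^{-2}\,2^{O(\rt)}$.
\end{corollary}

\begin{proof}
Set all weights to zero. For an instance $I$ of the recursion, let $M(I)$ be its set of optimal packings, and let $K$ be the number of guesses that attain the optimum. Each such guess $g$ defines a subset $M_g\subseteq M(I)$, which is a product of at most $2n$ sets $M(I')$. These subsets cover $M(I)$. A packing in $M(I)$ belongs to $M_g$ exactly if the interiors of its triangles avoid the guessed graph.

We apply the method of Karp, Luby, and Madras~\cite{KLM} from the bottom up. Suppose that for every child $I'$ we have a stored estimate of $|M(I')|$ and a sampler for $M(I')$. Suppose the estimate is correct, and the sampling probabilities are uniform, within factors of $e^{\pm\alpha}$, where $8n\alpha\le1$. Let $Z_g$ be the resulting estimate of $|M_g|$, and let $Z=\sum_g Z_g$.

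In a trial, we pick $g$ with probability $Z_g/Z$, sample a packing from $M_g$, and accept it if $g$ is the first guess whose set contains it. Each member of $M(I)$ is produced and accepted with probability $e^{\pm4n\alpha}/Z$. So a trial succeeds with probability $e^{\pm4n\alpha}|M(I)|/Z=\Omega(1/K)$. Repeating until success gives a sampler for $M(I)$ with error $e^{\pm 8n\alpha}$. The success rate in $O(Kn\alpha^{-2})$ trials gives an estimate of $|M(I)|$ with the same error, except with probability $2^{-n}$.

The depth is $O(\log n)$, so it suffices to start with $\alpha=\gamma\,n^{-O(\log n)}$. There are $2^{O(\rt)}$ instances, and each estimate is computed once. For large $n$, all estimates are correct with probability at least $7/8$. In that case the expected sampling time satisfies~(\ref{eq:rec}). By Markov's inequality, stopping at a suitable time limit adds at most $1/8$ to the failure probability.
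\end{proof}

\section{A Matching Lower Bound}

ETH implies that {\sc 3SAT} with at most $m$ variables and at most $m$ clauses cannot be solved in time $2^{o(m)}$~\cite{IPZ}. We encode such a formula with only $O(m^2/\log m)$ points. Two segments {\em cross} if their relative interiors meet in exactly one point.

\subsection{An Auxiliary Problem}

We use a variant of the covering problem from~\cite{F}. There, the segments are listed in the input. Here only their endpoints are given, so that many segments can share few points.

\begin{problem}
{\sc Covering by Spanned Segments}

{\bf Given:} Disjoint finite sets $Q$ (``pegs'') and $T$ (``targets'') in the plane.

{\bf Wanted:} Segments between pegs that cover $T$, no two of which cross.
\end{problem}

\begin{lemma}
\label{le:cover}
From a {\sc 3SAT} formula with at most $m$ variables and at most $m$ clauses, one can compute in polynomial time an instance $(Q,T)$ with $O(m^2/\log m)$ points and polynomially bounded integer coordinates, such that the following hold.
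\begin{enumerate}
\item[(a)] If a segment with endpoints in $Q\cup T$ has a target in its relative interior, then it is a non-vertical segment between pegs or a vertical segment between targets.
\item[(b)] If the formula is satisfiable, then $T$ can be covered by pairwise disjoint segments between pegs.
\item[(c)] If $T$ can be covered by segments between pegs, no two of which cross, then the formula is satisfiable.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $m\ge81$. Put
\[
b=\lfloor\tfrac14\log_3 m\rfloor,\qquad D=3^b\le m^{1/4},\qquad L=100D,\qquad S=\{0,2,4,\dots,2D-2\}.
\]

{\em Stages and strips.}
Divide the variables into at most $\lceil m/b\rceil$ groups of size at most $b$, and do the same with the clauses. Each group is a {\em stage}, and all variable stages come before all clause stages. A {\em choice} for a variable stage is a truth assignment to its variables. A choice for a clause stage selects one literal from each of its clauses. A stage has at most $D$ choices, so we can fix a map from $S$ onto them.

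Stage number $h$ occupies the vertical {\em strips} $2h-1$ and $2h$. Strip $k$ is given by $|x-x_k|\le1$, where $x_k=(2-\frac1{4L})k$. Consecutive strips overlap in width $\frac1{4L}$, and all other pairs of strips are disjoint.

\medskip
{\em Targets and rungs.}
Each strip has targets with indices $i=0,1,\dots,10D+2m$. They are divided into {\em classes}, defined below, and each class lies in one strip. A class $\kappa$ in strip $k$ has three parameters of its own, each within $0.001$ of the following values:
\[
\tau_\kappa\approx\begin{cases}0.3&\text{if $k$ is odd,}\\ 0&\text{if $k$ is even,}\end{cases}
\qquad w_{\kappa,0}\approx-0.05,\qquad w_{\kappa,1}\approx0.05 .
\]
If target $i$ of strip $k$ has class $\kappa$, it is placed at $(x_k,\,i+\tau_\kappa)$. For an even integer $s$ and $a\in\{0,1\}$, its {\em rung} with {\em shift} $s$ and {\em bit} $a$ is the segment
\[
y=i+\tau_\kappa+(-1)^{k+1}(L+s+w_{\kappa,a})(x-x_k),\qquad |x-x_k|\le1 .
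\]
The {\em row} of this rung is $j=i-s$. Its {\em foot} is its left end if $k$ is odd, and its right end if $k$ is even. The other end is its {\em head}. Their heights are
\begin{equation}
\label{eq:ends}
\text{foot: } -L+j+\tau_\kappa-w_{\kappa,a},\qquad
\text{head: } L+(j+2s)+\tau_\kappa+w_{\kappa,a}.
\end{equation}
Thus the rungs run in a zigzag. Heads meet in the middle of a stage, and feet meet between stages.

\medskip
{\em Pegs and classes.}
Assign the literals to distinct rows among $8D+1,\dots,8D+2m$. A rung is {\em admissible} if its shift lies in $S$ and it obeys these rules.
\begin{enumerate}
\item[(R1)] In an odd strip, a rung in a row of $\{0,\dots,8D\}\setminus\{4D\}$ has bit $0$.
\item[(R2)] In an even strip, a rung in row $4D$ has bit $1$.
\item[(R3)] In a variable stage, a rung has bit $0$ if its row belongs to a literal that is made false by the choice its shift encodes.
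\item[(R4)] In a clause stage, a rung has bit $1$ if its row belongs to a literal that is selected by the choice its shift encodes.
\end{enumerate}
Let $Q$ be the set of endpoints of admissible rungs.

Call a target {\em restricted} if one of its rungs with shift in $S$ violates a rule. This depends only on indices, not on the parameters. Every strip has at least one restricted target, by (R1) and (R2). It has at most $(b+11)D$ of them: the first two rules concern only indices $i\le10D$, and the last two concern at most $b$ indices per shift. Each restricted target forms a class by itself. The remaining targets of a strip form two classes, according to the parity of $i$.

A restricted target contributes at most $4D$ pegs. By~(\ref{eq:ends}), a peg of one of the two large classes is determined by whether it is a foot or a head, by a bit, and by one integer of absolute value $O(m)$. So a strip has $O(bD^2+m)=O(m)$ pegs and targets. There are $O(m/b)$ strips, which gives the claimed size.

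\medskip
{\em Choosing the parameters.}
Let $t$ be a target, and let $p,q$ be pegs or targets with $x(p)<x(t)<x(q)$. The $x$-coordinates determine a number $0<\lambda<1$ such that $t$ lies on $pq$ exactly if
\begin{equation}
\label{eq:col}
y(t)=\lambda y(p)+(1-\lambda)y(q).
\end{equation}
This is an affine equation in the parameters. We choose them so that each such equation fails unless it holds identically. To do so, fix the parameters one at a time. An equation excludes only one value of the last parameter that occurs in it. There are polynomially many equations, so all values can be taken from a grid of inverse polynomial spacing. At the end we scale all coordinates to integers.

Suppose that~(\ref{eq:col}) holds identically. Comparing the coefficients of the parameters $\tau$ shows that $p,q,t$ come from the same class. Hence $p$ and $q$ are pegs on the two borders of the strip of $t$, and $\lambda=1/2$. Comparing the coefficients of the parameters $w$ shows that they come from the same bit. Within a class, all target indices and all rows have the same parity. So $pq$ is a rung of $t$, with an even shift. If $t$ is restricted, then $t$ is alone in its class, and $p$ was created by this very rung. We have shown:
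\begin{quote}
($*$) Every non-vertical segment between points of $Q\cup T$ that has a target $t$ in its relative interior is a rung of $t$ between two pegs. If $t$ is restricted, this rung is admissible.
\end{quote}
No peg lies on a line $x=x_k$, so (a) follows.

\medskip
{\em Rungs in one strip.}
Rungs of different targets with the same shift are disjoint. Now take rungs of targets $i$ and $i+1$ with shifts $s$ and $s'$. The heights of their feet differ by $1-(s'-s)$ and those of their heads by $1+(s'-s)$, up to an error of at most $0.11$. If $s\ne s'$, then $|s'-s|\ge2$, and the two differences have opposite signs. So the rungs cross.

\medskip
{\em Rungs in consecutive strips.}
Take a rung with row $j$, shift $s\in S$ and bit $a$ in strip $k$, and a rung with row $j'$, shift $s'\in S$ and bit $a'$ in strip $k+1$. Call them {\em aligned} if
\[
j+2s=j'+2s'\quad\text{for odd $k$},\qquad\qquad j=j'\quad\text{for even $k$}.
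\]
We claim:
\begin{quote}
($**$) The two rungs cross if they are aligned and $(a,a')=(0,1)$. Otherwise they are disjoint.
\end{quote}
Their slopes have opposite signs and absolute values between $L-1$ and $L+2D$. So across the overlap of the strips, one rises and the other falls, each by an amount between $0.24$ and $0.26$. They end on opposite borders of the overlap. Let $g$ be the height of this end for the rung in the odd strip, minus that for the rung in the even strip. Then the rungs cross if $|g|<0.24$, and they are disjoint if $|g|>0.26$. For heads as well as for feet, (\ref{eq:ends}) gives
\[
g=z+0.3+0.1\,(a-a'),
\]
up to an error of at most $0.004$. Here $z$ is an integer that vanishes exactly if the rungs are aligned. The right-hand side equals $0.2$ if $z=0$ and $(a,a')=(0,1)$. In all other cases its absolute value is at least $0.3$. This proves ($**$).

\medskip
{\em Proof of (b).}
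Fix a satisfying assignment. For each stage, take a shift that encodes this assignment or selects only true literals, and use it for all targets in both strips. Give a rung bit $1$ exactly if its row is $4D$ or belongs to a true literal. All these rungs are admissible, and those in one strip are disjoint. Aligned rungs have the same row and hence the same bit. By ($**$), all the rungs are pairwise disjoint.

\medskip
{\em Proof of (c).}
For each target, pick one segment of the cover that contains it. By ($*$), it is a rung. Rungs of consecutive targets do not cross, so all picked rungs of a strip have the same shift. The strip has a restricted target, so this shift lies in $S$. Therefore all picked rungs are admissible, and every strip has one in each of the rows $0,\dots,8D+2m$.

Consider a stage with shift $s$ in its odd strip and shift $s'$ in its even strip. By (R2), the rung in row $4D$ of the even strip has bit $1$. It is aligned with the rung in row $j=4D+2(s'-s)$ of the odd strip, and $0\le j\le8D$. By ($**$), that rung also has bit $1$. Now (R1) gives $j=4D$, so $s=s'$.

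Consequently, picked rungs in consecutive strips are aligned whenever they have the same row. By ($**$), the bits in the row of a literal never increase from left to right. The shifts of the variable stages define a truth assignment. The shifts of the clause stages select a literal from every clause. By (R4), the row of a selected literal has bit $1$ in its clause stage, and hence in all variable stages. By (R3), the literal is true. So the formula is satisfied.
\end{proof}

\subsection{Tight Hardness of MaxMin Triangulations}

We can now pass to triangulations, by means of Fekete's close pairs~\cite{F}.

\begin{theorem}
\label{th:lower}
Unless ETH fails, no algorithm decides in time $2^{o(\rt)}$ whether $n$ points in the plane have a triangulation all of whose edges have at least a given length. This holds even if no three points are collinear and all coordinates are integers with $O(\log n)$ bits.
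\end{theorem}

\begin{proof}
Take the instance $(Q,T)$ of Lemma~\ref{le:cover}. A segment between two of its points either contains a given target or has distance at least $\delta$ from it, where $0<\delta<1$ and $1/\delta$ is polynomial in $m$. Choose $\varepsilon<\delta/10$ such that $1/\varepsilon$ is a polynomially bounded integer. Let $P$ consist of $Q$ and, for each $t\in T$, the two points $t^\pm=t\pm(0,\varepsilon)$. Call $t^-t^+$ a {\em short segment}.

Suppose that a segment between two points of $P\setminus\{t^-,t^+\}$ meets $t^-t^+$. The corresponding segment between points of $Q\cup T$ passes within $2\varepsilon$ of $t$, so it contains $t$. By (a), our segment either joins two pegs and contains $t$, or it joins two points of close pairs on the vertical line through $t$. Conversely, every segment between pegs that contains $t$ crosses $t^-t^+$.

We perturb $P$ twice, each time so little that crossing segments continue to cross and disjoint segments remain disjoint. First, move each point $(x,y)$ of a close pair to $(x+\eta y^2,y)$, for a small $\eta>0$. The close pairs from one vertical line now lie on a parabola, with $t^-$ and $t^+$ consecutive. This removes the second alternative above. Second, move the points one at a time on a finer grid, avoiding the lines through two earlier points. Inverse polynomial precision suffices for both steps.

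Now no three points are collinear. The segments that cross $t^-t^+$ are exactly the segments between pegs that originally contained $t$. The short segments have length at most $3\varepsilon$, and all other distances are at least $1/2$.

If the formula is satisfiable, extend the disjoint segments from (b) to a triangulation. Every short segment is crossed by one of them, so all edges have length at least $1/2$. Conversely, suppose a triangulation contains no short segment. Its edges form a maximal plane graph, so each short segment is crossed by an edge. These edges correspond to a cover of $T$ in which no two segments cross. By (c), the formula is satisfiable.

Finally, $n=O(m^2/\log m)$, and hence $\rt=O(m)$. An algorithm with running time $2^{o(\rt)}$ would therefore decide the formula in time $2^{o(m)}$.
\end{proof}

The same point sets give further tight bounds.

\begin{corollary}
\label{co:tight}
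Each of the following problems can be solved in time $2^{O(\rt)}$, but not in time $2^{o(\rt)}$ unless ETH fails:
\begin{enumerate}
\item approximating MaxMin Length triangulation within a factor $p(n)\ge1$, for any fixed polynomial $p$;
\item deciding whether a given set of segments on $n$ points contains a triangulation of these points;
\item finding a triangulation of minimum total cost, for given edge costs in $\{0,1\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds follow from Corollary~\ref{co:criteria}. In the proof of Theorem~\ref{th:lower}, the optimum is at least $1/2$ if the formula is satisfiable, and at most $3\varepsilon$ otherwise. The number $n$ does not depend on $\varepsilon$, so we may take $\varepsilon<1/(6p(n))$ for the first problem. For the second, allow all segments except the short ones. For the third, give cost $1$ to the short segments and cost $0$ to all others.
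\end{proof}

\section{Conclusions}

Under ETH, the complexity of MaxMin Length triangulation is $2^{\Theta(\rt)}$, and the same holds for optimal triangulation with general weights. Two questions remain. Our lower bound does not apply to the minimum total Euclidean length, for which an algorithm with running time $2^{O(\sqrt n)}$ may exist. We also do not know whether triangulations can be counted exactly in time $2^{O(\rt)}$. A canonical choice of the separators in Lemma~\ref{le:sep}, in the manner of~\cite{MM}, would be a natural route.

\begin{thebibliography}{99}

\bibitem{ACNS} M.~Ajtai, V.~Chv\'atal, M.~Newborn, and E.~Szemer\'edi.
Crossing-free subgraphs. {\em Ann. Discrete Math.}, 12:9--12, 1982.

\bibitem{BBKK} M.~de Berg, H.~L. Bodlaender, S.~Kisfaludi-Bak, and S.~Kolay.
An ETH-tight exact algorithm for Euclidean TSP. In {\em Proc. FOCS}, 2018.

\bibitem{BEEMT} M.~Bern, H.~Edelsbrunner, D.~Eppstein, S.~Mitchell, and T.~S. Tan.
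Edge insertion for optimal triangulations. {\em Discrete Comput. Geom.}, 10:47--65, 1993.

\bibitem{C} B.~Chazelle.
Filtering search: a new approach to query-answering. {\em SIAM J. Comput.}, 15:703--724, 1986.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II. {\em Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{DRS} J.~A. De Loera, J.~Rambau, and F.~Santos.
{\em Triangulations: Structures for Algorithms and Applications}. Springer, 2010.

\bibitem{ET} H.~Edelsbrunner and T.~S. Tan.
A quadratic time algorithm for the minmax length triangulation. {\em SIAM J. Comput.}, 22:527--551, 1993.

\bibitem{F} S.~P. Fekete.
The complexity of MaxMin length triangulation. arXiv:1208.0202, 2012.

\bibitem{FHHST} S.~P. Fekete, W.~Hellmann, M.~Hemmer, A.~Schmidt, and J.~Troegel.
Computing MaxMin edge length triangulations. {\em J. Comput. Geom.}, 9(1), 2018.

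\bibitem{GY} L.~J. Guibas and F.~F. Yao.
On translating a set of rectangles. In {\em Proc. STOC}, 1980.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity? {\em J. Comput. Syst. Sci.}, 63:512--530, 2001.

\bibitem{KLM} R.~M. Karp, M.~Luby, and N.~Madras.
Monte-Carlo approximation algorithms for enumeration problems. {\em J. Algorithms}, 10:429--448, 1989.

\bibitem{KS} C.~Knauer and A.~Spillner.
A fixed-parameter algorithm for the minimum weight triangulation problem based on small graph separators. In {\em Proc. WG}, 2006.

\bibitem{Li} A.~Lingas.
Subexponential-time algorithms for minimum weight triangulations and related problems. In {\em Proc. CCCG}, 1998.

\bibitem{LT} R.~J. Lipton and R.~E. Tarjan.
A separator theorem for planar graphs. {\em SIAM J. Appl. Math.}, 36:177--189, 1979.

\bibitem{Ll} E.~L. Lloyd.
On triangulations of a set of points in the plane. In {\em Proc. FOCS}, pages 228--240, 1977.

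\bibitem{LMS} D.~Lokshtanov, D.~Marx, and S.~Saurabh.
Slightly superexponential parameterized problems. {\em SIAM J. Comput.}, 47:675--702, 2018.

\bibitem{MM} D.~Marx and T.~Miltzow.
Peeling and nibbling the cactus: subexponential-time algorithms for counting triangulations and related problems. In {\em Proc. SoCG}, 2016.

\bibitem{Ma} J.~Matou\v{s}ek.
Efficient partition trees. {\em Discrete Comput. Geom.}, 8:315--334, 1992.

\bibitem{MR} W.~Mulzer and G.~Rote.
Minimum-weight triangulation is NP-hard. {\em J. ACM}, 55(2), 2008.

\bibitem{R} G.~Rote.
Estimating the number of nodes and paths in a DAG by following a random path. arXiv:2610.38586, 2026.

\end{thebibliography}

\end{document}
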